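\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title{Selmer groups of $p$-isogenies in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Averages of Selmer groups in quadratic twist families over function fields have been computed by topological methods, provided the order of the group is prime to the characteristic. Here we treat isogenies whose degree is the characteristic. Let $p$ be odd, and let $\phi$ be an isogeny of degree $p$, separable or not, between abelian varieties over a global function field of characteristic $p$ whose constant field has at least $p^{121}$ elements. We prove that the $\phi$-Selmer group has average size $1+\tau$ in quadratic twist families, where $\tau$ is the Selmer ratio. The constant field is held fixed, and the error term saves a power. In particular, we obtain the average sizes of the Frobenius and Verschiebung Selmer groups of the twists of any elliptic curve over such a field.
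\end{abstract}

\section{Introduction}

The conjectures of Poonen and Rains \cite{PR} on the distribution of $p$-Selmer groups are stated for every global field and every prime $p$, the characteristic included. Away from the characteristic much is known. Ellenberg and Landesman \cite{EL} and Landesman and Levy \cite{LL} computed moments of Selmer groups in quadratic twist families over function fields. They lift the relevant moduli spaces to characteristic zero and study their topology, which requires the order of the Selmer group to be invertible in the field. At the characteristic, the bounds of de Jong \cite{dJ} and Achenjang \cite{Ach} rest on parametrizations special to the primes $3$ and $2$. As far as we know, no Selmer average has appeared in the literature at a characteristic $p\geq5$ over a fixed constant field.

In characteristic $p$ the first question concerns isogenies. Multiplication by $p$ on an elliptic curve $E$ factors through the Frobenius $\Fr:E\to E^{(p)}$ and the Verschiebung $\Ver:E^{(p)}\to E$, and $p$-descent is carried out through these two maps \cite{Ul,Vo}. For an isogeny of degree $3$ over a number field, Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite{BKLS} proved that the Selmer group has average size $1+\tau$ under quadratic twisting, with $\tau$ the Selmer ratio. We prove the same formula for every isogeny of degree $p$ in every odd characteristic $p$, over a large constant field.

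Let $q$ be a power of the odd prime $p$, let $X$ be a smooth, projective, geometrically connected curve of genus $g_X$ over $\F_q$, and set $K:=\F_q(X)$. For an isogeny $\phi:A\to B$ of abelian varieties over $K$, denote by $\hat\phi$ the dual isogeny, and define in flat cohomology
\[
\Sel(\phi):=\ker\Bigl(H^1(K,\ker\phi)\to\prod_vH^1(K_v,A)\Bigr).
\]
For $d\in K^\times/K^{\times2}$, write $\phi_d:A_d\to B_d$ for the quadratic twist and $2n(d)$ for the degree of the branch divisor of $K(\sqrt d)$. By an \emph{$S$-family} $\cF$ we mean the set of all $d$ with prescribed image in $K_v^\times/K_v^{\times2}$ for each $v$ in a finite set $S$ of places. Put $\cF_n:=\{d\in\cF\mid n(d)=n\}$.

\begin{theorem}\label{T: main}
Suppose $q>(2p^2+7p)^{36}$, as is the case if $q\geq p^{121}$. Let $\phi$ be an isogeny of degree $p$ between abelian varieties over $K$. There is a finite set of places $S_0$ such that the following holds for every $S$-family $\cF$ with $S\supset S_0$. The ratio
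\[
\tau:=\#\Sel(\phi_d)/\#\Sel(\hat\phi_d)
\]
has the same value for all but finitely many $d\in\cF$, and for some $c>0$,
\[
\frac1{\#\cF_n}\sum_{d\in\cF_n}\#\Sel(\phi_d)=1+\tau+O(q^{-cn}).
\]
\end{theorem}

The bound on $q$ does not depend on $X$ or on $\phi$. For elliptic curves the constant is easily made explicit.

\begin{corollary}\label{C: elliptic}
Let $q$ be as above, and let $E/K$ be a semistable ordinary elliptic curve whose minimal discriminant has degree $12h$. Let $\cF$ be an $S$-family with $S$ sufficiently large, and let $s$ be the number of places at which the twists $E_d$, $d\in\cF$, have split multiplicative reduction. Then the average sizes of $\Sel(\Fr_d)$ and $\Sel(\Ver_d)$ over $\cF_n$ tend respectively to
\[
1+p^{s}q^{-(p-1)h}\qquad\text{and}\qquad1+p^{-s}q^{(p-1)h}.
\]
\end{corollary}

\begin{corollary}\label{C: bounded}
Let $q$ be as above, and let $A/K$ be an abelian variety of dimension $g$ and $p$-rank at most one, for instance any elliptic curve. The average of $(\#\Sel_p(A_d))^{1/2g}$ over all $d$ with $n(d)=n$ is bounded as $n\to\infty$. In particular, the $p$-Selmer group of $A_d$ and the $p$-torsion of its Tate--Shafarevich group have bounded average dimension.
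\end{corollary}

\medskip\noindent{\bf Remark.} We do not determine the average size of the full $p$-Selmer group, nor any higher moment. We expect that the hypothesis on $q$ is unnecessary, but our proof uses it.

\medskip\noindent{\bf Remark.} A Selmer class for the twist $y^2=f$ is essentially an eigenvector of the Hasse--Witt operator $x\mapsto f^{(p-1)/2}x^p$ on coherent cohomology. Heuristics for such operators were proposed by Cais, Ellenberg and Zureick-Brown \cite{CEZB}. For $p=3$, where the operator is linear in $f$, the distribution of its kernel was found by Garton, Thunder and Weir \cite{GTW}. We fix the eigenvector and count the $f$, which gives about $n$ equations in about $2n$ unknowns. As in the circle method, the count is governed by a singular locus, and the classes $x$ are divided according to the size of their denominators; compare \cite{Bi,Sa}. The singular locus is controlled in Section \ref{S: singular}, using the fact that $x^p$ has derivative zero.

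\section{The twisted family}\label{S: family}

A group scheme of order $p$ over $K$ is \'etale, multiplicative, or isomorphic to $\alpha_p$. The theorem for $\hat\phi$ implies the theorem for $\phi$, since $\tau(1+\tau^{-1})=1+\tau$. We may therefore assume that $G:=\ker\phi$ is not multiplicative. Then $G$ is the kernel of
\[
\wp:\mathbb G_a\to\mathbb G_a,\qquad\wp(x)=x^p-bx,
\]
for some $b\in K$, where $b=0$ if $G=\alpha_p$. Choose a nonempty finite set $S_0$ outside which $\phi$ extends to an isogeny of abelian schemes with kernel $\ker\wp$, and outside which $b$, if nonzero, is a unit. Fix an $S$-family $\cF$ with $S\supset S_0$, and represent its local classes by elements $d_v\in\cO_v$ of valuation $0$ or $1$. Set
\[
m:=(p-1)/2.
\]
Implied constants may depend on $K$, $\phi$ and $\cF$, and $n$ is taken large in terms of these data unless we say otherwise.

\bigskip\noindent{\bf Local conditions.} A class $d$ with $n(d)=n$ is the same as an isomorphism class of pairs $(L,f)$, where $L$ is a line bundle of degree $n$ and $f\in H^0(L^2)$ has reduced divisor. We call such an $f$ reduced. The quadratic algebra is $K':=K\oplus L_K^{-1}$, with multiplication defined by $f$, and $\wp$ acts on the second summand by
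\[
\wp_f(x):=f^mx^p-bx.
\]
Since $p$ is odd, the cohomology groups and Kummer images for $\phi_d$ are the minus parts of those for $\phi$ over $K'$. Thus $H^1(K,G_d)=L_K^{-1}/\wp_fL_K^{-1}$, and likewise over each $K_v$.

Let $v\notin S$, and let $\cO'$ be the maximal order of $K'\otimes K_v$. By Lang's theorem, the Kummer image of $\phi$ over $K'\otimes K_v$ is the image of $H^1(\cO',\ker\wp)=\cO'/\wp\cO'$. Hence the Kummer image of $\phi_d$ at $v$ is the image of the lattice $L^{-1}\otimes\cO_v$.

Let $v\in S$. Put $\wp_v(x):=d_v^mx^p-bx$, and let $\Lambda_v\subset K_v$ be the preimage of the Kummer image in $K_v/\wp_vK_v$. Zariski locally, the torsor $A_{d_v}\to B_{d_v}$ has an equation $\wp_v(z)=h(y)$, and the connecting map sends $y$ to the class of $h(y)$. Since $A_{d_v}$ is smooth, $(y,z)\mapsto h(y)-\wp_v(z)$ is a submersion, so $\Lambda_v$ is open. Since $B_{d_v}(K_v)$ is compact, $\Lambda_v$ is the sum of $\wp_vK_v$ and a compact set.

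Choose positive integers $i_v$ and $j_v$ with
\[
\fm_v^{j_v}\subset\Lambda_v,\qquad pi_v\geq j_v,\qquad b\,\fm_v^{i_v}\subset\fm_v^{j_v}.
\]
Choose a finite subgroup $R_v\subset\Lambda_v$ which maps isomorphically onto $\Lambda_v/(\wp_vK_v+\fm_v^{j_v})$. Define
\[
D_1:=\sum_{v\in S}i_vv,\qquad D_2:=\sum_{v\in S}j_vv,\qquad R:=\prod_{v\in S}R_v,\qquad\iota:=\prod_{v\in S}[\wp_v^{-1}(\fm_v^{j_v}):\fm_v^{i_v}].
\]
Finally, fix a divisor $M=\sum_{v\in S}M_vv$ with $M_v\geq2$ and $\fm_v^{M_v-1}R_v\subset\fm_v^{j_v}$.

\bigskip\noindent{\bf Parameters.} Let $L$ have degree $n$, and let $\theta$ be a generator of $L|_M$. The number of isomorphism classes of pairs $(L,\theta)$ is finite and independent of $n$. Consider the affine space
\[
\cA=\cA(L,\theta):=\{f\in H^0(L^2)\mid f\equiv d_v\theta^2\bmod\fm_v^{M_v}\text{ for all }v\in S\},
\]
and let $\cA^\red$ be its subset of reduced sections. Every $d\in\cF_n$ arises from the same number of isomorphism classes of triples $(L,\theta,f)$ with $f\in\cA^\red$. So it is enough to average over $\cA^\red$, uniformly in $(L,\theta)$. For $f\in\cA$ and $v\in S$ there is a local generator $\theta_v$ of $L$ with $f=d_v\theta_v^2$ and $\theta_v\equiv\theta\bmod\fm_v^{M_v-1}$. It identifies $\wp_f$ with $\wp_v$.

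\bigskip\noindent{\bf Frobenius.} Set $\cL_i:=L^{-1}(-D_i)$ for $i=1,2$, and
\[
V:=H^1(X,\cL_1),\qquad W:=H^1(X,\cL_2).
\]
Both spaces have dimension $n+O(1)$. We regard $H^1(\cL_i)$ as the space of ad\`eles of $L^{-1}$ modulo $L_K^{-1}+\hat\cL_i$, where $\hat\cL_i:=\prod_v\cL_i\otimes\cO_v$. Then $x\mapsto f^mx^p$ and $x\mapsto bx$ are additive maps from $V$ to $W$. We identify $r\in R$ with the ad\`ele $(r_v\theta_v^{-1})_{v\in S}$. By the choice of $M$, its class $[r]\in W$ does not depend on $f$. For any $f\in\cA$, let $N(f)$ be the number of solutions $(x,r)\in V\times R$ of
\begin{equation}\label{E: main}
f^mx^p=bx-[r]\qquad\text{in }W.
\end{equation}

\bigskip\noindent{\bf Denominators.} Let $k:=\overline\F_q$. For an effective divisor $D$ on $X_k$, write $\langle D\rangle$ for the kernel of $H^1(\cL_i)\to H^1(\cL_i(D))$ over $k$. For $x\in V\otimes k$, define
\[
\delta(x):=\min\{\deg D\mid x\in\langle D\rangle\}.
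\]
For $e<n$, the spaces $\langle D\rangle$ with $\deg D=e$ form a vector bundle over a symmetric power of $X$, so the locus $\delta\leq e$ is closed. If $x\in\langle D\rangle\cap\langle D'\rangle$ with $\deg(D+D')<n$, then the two polar parts representing $x$ agree, because $H^0(\cL_1(D+D'))=0$. Hence for $x\in V$ with $\delta(x)<n/2$ the minimal divisor is unique, and so it is defined over $\F_q$. It follows that
\begin{equation}\label{E: few}
\#\{x\in V\mid\delta(x)\leq e\}=O(q^{2e})\qquad(e<n/2).
\end{equation}

\begin{lemma}\label{L: selmer}
Let $c_0$ be any sufficiently large constant. For $n$ large and $f\in\cA^\red$ we have $N(f)=\iota\,\#\Sel(\phi_d)$, and exactly $\iota$ solutions of \eqref{E: main} satisfy $\delta(x)\leq c_0$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the group of triples $(y,\mathbf x,r)$, with $y\in L_K^{-1}$, $\mathbf x$ an ad\`ele modulo $\hat\cL_1$, and $r\in R$, such that $y-\wp_f\mathbf x-r\in\hat\cL_2$. It contains $L_K^{-1}$ by $x\mapsto(\wp_fx,x,0)$. Since $H^0(\cL_2)=0$, the quotient $\mathcal T/L_K^{-1}$ is the group of solutions of \eqref{E: main}.

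The image of $(y,\mathbf x,r)\mapsto y$ consists of the $y$ which satisfy all the local conditions. On the kernel we have $r=0$ and $\wp_f\mathbf x\in\hat\cL_2$. At $v\notin S$ this makes $\mathbf x_v$ integral over $\cO_v$, so that $\mathbf x_v\in L^{-1}\otimes\cO_v$ because $f$ is reduced. Thus the kernel has order $\iota$. For all but finitely many $d$ the map $\wp_f$ is injective on $L_K^{-1}$. We obtain a surjection $\mathcal T/L_K^{-1}\to\Sel(\phi_d)$ whose kernel has order $\iota$, and $\delta$ is bounded on this kernel.

Conversely, suppose $\delta(x)\leq c_0$. Then we may choose $\mathbf x$ with polar divisor of bounded degree, and $y$ has the same property. As $L^{-1}$ has degree $-n$, this forces $y=0$.
\end{proof}

\section{Dual theory}

Let $\Omega$ be the canonical bundle of $X$. By Serre duality, $W^\vee=H^0(L(D_2)\otimes\Omega)$. Under the pairing $\mathrm{Tr}_{\F_q/\F_p}\sum_v\mathrm{Res}_v$, the adjoint of $\wp_f$ is
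\[
\wp_f^*(u):=\mathcal C(f^mu)-bu,
\]
where $\mathcal C$ is the Cartier operator, which carries rational sections of $L^p\otimes\Omega$ to rational sections of $L\otimes\Omega$.

We use two standard facts from flat duality (\cite{AM} and \cite[Chapter III, \S\S5--7]{Mi}). First, over $K$ or $K_v$, the first cohomology group of the Cartier dual of $G_d$ is $\ker\wp_f^*$, and the local cup product is the residue pairing. Second, the Kummer images of $\phi_d$ and $\hat\phi_d$ are exact annihilators of one another.

\begin{lemma}\label{L: ratio}
For $n$ large and $d\in\cF_n$,
\[
\frac{\#\Sel(\phi_d)}{\#\Sel(\hat\phi_d)}=\frac{\#R\cdot\#V}{\iota\cdot\#W}=\frac{\#R}{\iota}\,q^{\deg D_1-\deg D_2}=:\tau.
\]
If $\phi$ is separable, then $\tau=\prod_v\#\bigl(B_d(K_v)/\phi_dA_d(K_v)\bigr)/\#G_d(K_v)$.
\end{lemma}

\begin{proof}
By the facts above, $\Sel(\hat\phi_d)$ consists of the rational sections of $L\otimes\Omega$ which annihilate $\hat\cL_2$, $R$, and the image of $\wp_f$ on ad\`eles. It is therefore dual to the cokernel of the map $V\times R\to W$ given by $(x,r)\mapsto\wp_fx+[r]$. The kernel of this map has order $\iota\,\#\Sel(\phi_d)$, which gives the first formula.

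If $b\neq0$, take $i_v$ large and $j_v=i_v+\ord_vb$. Then $\wp_v$ maps $\fm_v^{i_v}$ bijectively onto $\fm_v^{j_v}$, and $\deg D_1=\deg D_2$. So $R_v$ is isomorphic to the Kummer image and $\iota=\prod_{v\in S}\#G_d(K_v)$. The factors at $v\notin S$ equal $1$.
\end{proof}

\section{Singular locus}\label{S: singular}

In this section we work over $k$. Let $M'\geq M$ be a divisor of degree at most $n/2$, and put $U:=H^0(L^2(-M'))$. For fixed $x$, the derivative of $f\mapsto f^mx^p$ in the direction $\dot f\in U$ is $mf^{m-1}\dot fx^p$. The dual of its cokernel is
\[
Z(f,x):=\{u\in W^\vee\mid\langle u,f^{m-1}\dot fx^p\rangle=0\text{ for all }\dot f\in U\}.
\]

\bigskip\noindent{\bf Two differentials.} Let $f\in H^0(L^2)$ be nonzero, and suppose $f^mx^p\in\langle D\rangle$ for an effective divisor $D$. Represent $x$ by an ad\`ele $(x_P)$. There is a rational section $y$ of $L^{-1}$ such that the local sections
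\[
e_P:=f^mx_P^p-y
\]
of $L^{-1}$ have poles bounded by $D$. Let $\nabla$ be the canonical connection on $L^{-p}$, whose horizontal sections are the $p$-th powers. Define a rational section of $L\otimes\Omega$ by
\[
\eta:=f^{m+1}\nabla(y/f^m)=f\,dy-my\,df.
\]
Here and below, derivatives are taken in any local trivialization of $L$. Since $d(x_P^p)=0$, at every point $P$ we have
\begin{equation}\label{E: eta}
\eta=-f\,de_P+me_P\,df.
\end{equation}
If $\eta=0$, then $y=f^mx_0^p$ for a rational section $x_0$ of $L^{-1}$, and $e_P=f^m(x_P-x_0)^p$. Hence
\begin{equation}\label{E: eta zero}
\eta=0\quad\Longrightarrow\quad x\in\Bigl\langle\Bigl\lfloor\frac{m\dv f+D}{p}\Bigr\rfloor+D_1\Bigr\rangle.
\end{equation}

Now let $u\in Z(f,x)$. The ad\`ele $(uf^{m-1}x_P^p)$ has trivial class in $U^\vee=H^1(L^{-2}(M')\otimes\Omega)$, and it differs from $(ue_P/f)$ by a rational section. So there is a rational differential $\alpha(u)$ such that
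\begin{equation}\label{E: alpha}
(ue_P-\alpha(u))/f\quad\text{has poles bounded by $M'$, for every $P$.}
\end{equation}
It is unique because $L^{-2}(M')\otimes\Omega$ has negative degree, and hence it is linear in $u$. By \eqref{E: alpha},
\begin{equation}\label{E: alpha poles}
\alpha(u)\in H^0(\Omega(D_2+M'+D)).
\end{equation}
If $\alpha(u)=0$, then \eqref{E: eta} and \eqref{E: alpha} give
\begin{equation}\label{E: beta}
\beta(u):=\frac{u\eta}{f}=-u\,de_P+m\,\frac{ue_P}{f}\,df\ \in\ H^0(\Omega^{\otimes2}(D_2+M'+2D)).
\end{equation}
Note that $L$ does not appear in the bundles of \eqref{E: alpha poles} and \eqref{E: beta}.

Fix an effective divisor $D_0$ supported on $S$, independent of $(L,\theta)$, with $[r]\in\langle D_0\rangle$ for all $r\in R$. Fix $c_0$ as in Lemma \ref{L: selmer} with $c_0\geq\deg D_0+2\deg D_1$.

\begin{lemma}\label{L: tangent}
Take $M'=M$. If $f$ is reduced and $(x,r)$ satisfies \eqref{E: main} with $\delta(x)>c_0$, then $\dim Z(f,x)\leq3\delta(x)+O(1)$.
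\end{lemma}

\begin{proof}
By \eqref{E: main} we may take $\deg D=\delta(x)+\deg D_0$. For every integer $j\geq0$ we have $\lfloor(m+j)/p\rfloor\leq j/2$. If $\eta$ were zero, \eqref{E: eta zero} would give $\delta(x)\leq\frac12\deg D+\deg D_1$, contrary to $\delta(x)>c_0$. Thus $\eta\neq0$, and $\beta$ is injective on $\ker\alpha$. The spaces in \eqref{E: alpha poles} and \eqref{E: beta} have total dimension at most $3\deg D+O(1)$.
\end{proof}

\bigskip\noindent{\bf Singular points at infinity.} For $f\neq0$ put $Q_f:=\lfloor(m/p)\dv f\rfloor$. Define the cones
\begin{align*}
\Sigma_x&:=\{0\}\cup\{f\in U\mid f^mx^p=0\text{ and }Z(f,x)\neq0\},\\
I_x&:=\{0\}\cup\{f\in H^0(L^2)\setminus\{0\}\mid x\in\langle Q_f+D_1\rangle\}.
\end{align*}
The first is evidently closed, and the proof of Lemma \ref{L: jumps} will show that the second is closed.

\begin{lemma}\label{L: infinity}
$\dim\Sigma_x\leq\dim I_x+2\deg M'+O(1)$.
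\end{lemma}

\begin{proof}
Choose a point $P_0$ outside $D_2+M'$, and set $\ell:=\deg(D_2+M')+4g_X+2$. Fix an ad\`ele $(x_P)$ representing $x$. Let $\Sigma'\subset\Sigma_x$ be the locus where $\ord_{P_0}f\geq\ell$ and where $(f^mx_P^p)$ has trivial class in $H^1(\cL_2(-\ell P_0))$. This group maps onto $W$ with kernel of dimension $\ell$. So $\Sigma'$ is cut out of $\Sigma_x$ by $2\ell$ homogeneous equations, and $\dim\Sigma'\geq\dim\Sigma_x-2\ell$. It suffices to show $\Sigma'\subset I_x$.

Let $f\in\Sigma'$ and $u\in Z(f,x)$ be nonzero. We may apply the construction above with $D=0$ and with $\ord_{P_0}e_{P_0}\geq\ell$. By \eqref{E: alpha}, $\alpha(u)$ vanishes to order at least $\ell$ at $P_0$. This exceeds the degree of the bundle in \eqref{E: alpha poles}, so $\alpha(u)=0$. By \eqref{E: beta}, $\beta(u)$ vanishes to order at least $\ell-1$ at $P_0$, so $\beta(u)=0$ for the same reason. Therefore $\eta=0$, and $f\in I_x$ by \eqref{E: eta zero}.
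\end{proof}

We call $x$ \emph{minor} if $\delta(x)\geq n/6$.

\begin{lemma}\label{L: jumps}
For $j\geq1$, the number of minor $x\in V$ with $\dim I_x\geq j$ is $O(p^{3n}q^{11n/6-j})$.
\end{lemma}

\begin{proof}
By the degree of an affine variety we mean the sum of the degrees of its irreducible components. We use the following forms of B\'ezout's inequality \cite{He}. A variety in $\mathbb A^N$ defined by $s$ equations of degree at most $e$ has degree at most $e^{\min(N,s)}$. Linear sections and closures of linear projections do not increase the degree. A variety of degree $\Delta$ and dimension $t$ contains at most $\Delta q^t$ points of $\F_q^N$.

Let $I:=\{(x,f)\mid f\in I_x\}$. Lift a basis of $V$ to ad\`eles $\mathbf x_i$, write $x=\sum t_i\mathbf x_i$, and use the $t_i^p$ as coordinates on $V\otimes k$. This change of coordinates is a homeomorphism which preserves $\F_q$-points. The ad\`ele $f^m\sum t_i^p\mathbf x_i^p$ lies in a fixed finite-dimensional space, and is a polynomial of degree $m+1$ in our coordinates. When its class in $H^1(L^{-1})$ vanishes, there is a unique rational section $y$ with the same polar parts. This $y$ is a linear function of the ad\`ele, and we extend that function linearly to the whole finite-dimensional space. Arguing as for \eqref{E: eta zero}, a pair $(x,f)$ lies in $I$ exactly when the class vanishes and $f\,dy-my\,df=0$. These equations have degree at most $m+2\leq p$ in $3n+O(1)$ variables. So $I$ is closed, of degree $O(p^{3n})$.

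Let $I^\circ$ be the open subset of $I$ where $f\neq0$ and $x$ is minor. Consider the part of $I^\circ$ where $Q_f$ has degree $e$ and is supported on $s$ points. The divisor $Q_f$ depends on $s$ parameters. A point of multiplicity $e_P\geq1$ in $Q_f$ satisfies $\ord_Pf\geq pe_P/m>2e_P$, so $f$ then depends on at most $2n-2e-s+1$ parameters. Finally, $x$ depends on at most $e+\deg D_1$ parameters. The total is $2n-e+O(1)$, and $e+\deg D_1\geq\delta(x)\geq n/6$. Hence
\[
\dim I^\circ\leq11n/6+O(1).
\]

Cut the closure of $I^\circ$ by $j$ general affine linear equations in $f$, and project to $V\otimes k$. The closure of the image has degree $O(p^{3n})$ and dimension at most $11n/6-j+O(1)$. It contains each of the finitely many minor $x\in V$ with $\dim I_x\geq j$.
\end{proof}

\section{Counting eigenvectors}

\noindent{\bf Minor classes.} Let $N^*(f)$ be the number of solutions of \eqref{E: main} with $x$ minor. We need two results on varieties over finite fields. By the theorem of Hooley and Katz \cite{Ho}, a projective complete intersection of dimension $t$ whose singular locus has dimension at most $s\geq-1$ has
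\[
\#\mathbb P^t(\F_{q^\nu})+O(q^{\nu(t+s+1)/2})
\]
points over $\F_{q^\nu}$, with a constant independent of $\nu$. By a theorem of Bombieri \cite{Bo}, the zeta function of a variety in $\mathbb A^a$ defined by $w$ equations of degree at most $m$ has at most $(4m+9)^{a+w}$ zeros and poles.

\begin{theorem}\label{T: minor}
Let $M'\geq M$ be a divisor over $\F_q$ of degree at most $n/2$, and let $\cA'\subset\cA$ be a coset of $U=H^0(L^2(-M'))$. Then
\[
\sum_{f\in\cA'}N^*(f)=\iota\tau\,\#\cA'+O\bigl(n\,(2p^2+7p)^{3n}\,q^{23n/12+2\deg M'}\bigr).
\]
\end{theorem}

\begin{proof}
Put $a:=\dim U=2n-\deg M'+O(1)$ and $w:=\dim W=n+O(1)$. Fix $(x,r)$, and set $\sigma:=\dim\Sigma_x$. Equation \eqref{E: main} defines a subscheme $Y$ of the affine space $\cA'$ by $w$ equations of degree at most $m$. Homogenizing them to degree $m$ gives $\overline Y\subset\mathbb P^a$. Its section $Y_\infty$ at infinity is defined by $f^mx^p=0$ in $\mathbb P(U)$, and the Jacobian matrix of $Y_\infty$ has rank $w$ outside $\mathbb P(\Sigma_x)$.

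Suppose $\sigma<a-w$. Then $Y_\infty$ is a complete intersection of dimension $a-w-1$, singular in dimension at most $\sigma-1$. It follows that $\overline Y$ is a complete intersection of dimension $a-w$, singular in dimension at most $\sigma$. If instead $\sigma\geq a-w$, then $\dim Y_\infty\leq\sigma-1$, and so $\dim Y\leq\sigma$. In both cases,
\[
\#Y(\F_{q^\nu})-q^{\nu(a-w)}=O_Y(q^{\nu\vartheta}),\qquad\vartheta:=\max\Bigl(\sigma,\frac{a-w+\sigma+1}{2}\Bigr).
\]
By Bombieri's theorem the left side is a sum of at most $(4m+9)^{a+w}+1$ terms $\pm\gamma^\nu$. After cancellation, every $\gamma$ that remains must satisfy $|\gamma|\leq q^\vartheta$. Taking $\nu=1$, and noting $4m+9=2p+7$, we obtain the uniform estimate
\[
\#Y(\F_q)=q^{a-w}+O\bigl((2p+7)^{3n}q^\vartheta\bigr).
\]

We now sum over $r$ and over minor $x$. By \eqref{E: few} there are $\#V+O(q^{n/3})$ minor classes. By Lemma \ref{L: ratio}, the main terms add up to $\iota\tau q^a+O(q^{4n/3})$. For the error terms, group the $x$ according to $j=\dim I_x$, which takes $O(n)$ values. Lemma \ref{L: infinity} gives
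\[
\vartheta\leq\max\Bigl(j,\frac{n+j}{2}\Bigr)+2\deg M'+O(1),
\]
and by Lemma \ref{L: jumps} the number of such $x$ is $O(p^{3n}q^{\min(n,\,11n/6-j)})$. Finally,
\[
\min\Bigl(n,\frac{11n}{6}-j\Bigr)+\max\Bigl(j,\frac{n+j}{2}\Bigr)\leq\frac{23n}{12},
\]
the maximum being attained at $j=5n/6$.
\end{proof}

\bigskip\noindent{\bf Major classes.} Fix $(x,r)$ with $c_0<\delta(x)<n/6$, and take $M'=M$. By Lemma \ref{L: tangent}, the tangent space to $Y$ at a reduced $f$ has dimension at most $n+3\delta(x)+O(1)\leq3n/2+O(1)$. By B\'ezout's inequality, $Y$ contains $O(p^nq^{3n/2})$ points of $\cA^\red$. By \eqref{E: few} there are $O(q^{n/3})$ such pairs $(x,r)$. Together with Lemma \ref{L: selmer}, this shows
\begin{equation}\label{E: major}
\sum_{f\in\cA^\red}N(f)=\iota\,\#\cA^\red+\sum_{f\in\cA^\red}N^*(f)+O(p^nq^{11n/6}).
\end{equation}

From now on assume $q>(2p^2+7p)^{36}$. Then \eqref{E: major} and Theorem \ref{T: minor} with $\cA'=\cA$ imply
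\begin{equation}\label{E: upper}
\sum_{f\in\cA^\red}N(f)=O(q^{2n}).
\end{equation}
After enlarging the constant, this holds for every $n\geq0$.

\section{The average}

\noindent{\bf Square factors.} Theorem \ref{T: minor} counts sections which need not be reduced, and we must remove these. For $f\in\cA$ put $H_f:=\lfloor\frac12\dv f\rfloor$, a divisor prime to $S$. Write $q_v$ for the order of the residue field at $v$. Recall that an effective divisor of degree at most $2n$ is supported on $o(n)$ places.

\begin{lemma}\label{L: tail}
For $0\leq t\leq n$, the sum of $N(f)$ over the $f\in\cA$ with $\deg H_f=t$ is at most $q^{2n-t/2+o(n)}$.
\end{lemma}

\begin{proof}
Let $H=H_f=\sum h_vv$ and $L_1:=L(-H)$. We may regard $f$ as a reduced element $f_1$ of $\cA(L_1,\theta)$. The inclusion $L^{-1}\subset L_1^{-1}$ induces a homomorphism from the solutions of \eqref{E: main} for $f$ to those for $f_1$. An element of its kernel has $r=0$, and $x$ is represented by a polar part $\tilde x$ in $\cL_1(H)/\cL_1$. Then $\wp_f\tilde x$ is a polar part in $\cL_2(H)/\cL_2$ with trivial class in $W$. As $\cL_2(H)$ has negative degree, $\wp_f\tilde x=0$. Therefore
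\[
N(f)\leq N(f_1)\prod_{v\mid H}\kappa_v,\qquad\kappa_v:=\#\{x\in\fm_v^{-h_v}/\cO_v\mid f^mx^p-bx\in\cO_v\}.
\]

If $b\neq0$, then $b$ is a unit at $v$. A nonzero $x$ counted by $\kappa_v$ has a pole of order exactly $\frac12\ord_vf$, and there are at most $p-1$ choices for its leading coefficient. Since these $x$ form a group together with $0$, we get $\kappa_v\leq p$. If $b=0$, then $\kappa_v=q_v^{\lfloor m\ord_v(f)/p\rfloor}$. In both cases,
\[
\kappa_v\leq p\,q_v^{h_v-1}\quad\text{if }f_1(v)\neq0,\qquad\qquad\kappa_v\leq p\,q_v^{h_v}\quad\text{if }f_1(v)=0.
\]
Fix $(L_1,\theta,f_1)$ up to isomorphism. Summing these bounds over all $H$ of degree $t$, we get at most
\[
q^{3t/2}\prod_{f_1(v)\neq0}\Bigl(1+p\sum_{h\geq1}q_v^{-1-h/2}\Bigr)\prod_{f_1(v)=0}\Bigl(1+p\sum_{h\geq1}q_v^{-h/2}\Bigr)=q^{3t/2+o(n)}.
\]
The section $f$ is determined by $H$ and the isomorphism class of $(L_1,\theta,f_1)$, and there are boundedly many classes of pairs $(L_1,\theta)$ of degree $n-t$. The lemma now follows from \eqref{E: upper} in degree $n-t$.
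\end{proof}

\bigskip\noindent{\bf Average formula.} Let $\mu$ be the M\"obius function on effective divisors prime to $S$, and put $\cA_H:=\{f\in\cA\mid\dv f\geq2H\}$. Then
\[
\sum_{f\in\cA^\red}\bigl(N^*(f)-\iota\tau\bigr)=\sum_H\mu(H)\sum_{f\in\cA_H}\bigl(N^*(f)-\iota\tau\bigr).
\]
Choose $0<\epsilon<1/5$ so small that $(2p^2+7p)^3q^{5\epsilon}<q^{1/12}$.

If $\deg H\leq\epsilon n$, then $\cA_H$ is a coset of $H^0(L^2(-M-2H))$ by Riemann--Roch. There are $O(q^{\epsilon n})$ such $H$. By Theorem \ref{T: minor} they contribute
\[
O\bigl(n\,(2p^2+7p)^{3n}q^{23n/12+5\epsilon n}\bigr).
\]
Each $f$ lies in $\cA_H$ for at most $q^{o(n)}$ reduced divisors $H$, and $O(q^{2n-t})$ sections $f$ have $\deg H_f=t$. So by Lemma \ref{L: tail}, the terms with $\deg H>\epsilon n$ contribute at most $q^{2n-\epsilon n/2+o(n)}$. Both contributions are $O(q^{(2-c)n})$ for some $c>0$. Combining this with \eqref{E: major} and Lemma \ref{L: selmer}, and decreasing $c$ if necessary, we find
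\[
\sum_{f\in\cA^\red}\#\Sel(\phi_d)=(1+\tau)\,\#\cA^\red+O(q^{(2-c)n}).
\]
The same sieve gives $\#\cA^\red\sim\#\cA\prod_{v\notin S}(1-q_v^{-2})\gg q^{2n}$. Summing over the pairs $(L,\theta)$, and recalling Lemma \ref{L: ratio}, we have proved Theorem \ref{T: main}.

\bigskip\noindent{\bf Consequences.} In the situation of Corollary \ref{C: elliptic}, the isogeny $\Ver$ is separable and is dual to $\Fr$. Comparing Haar measures on N\'eron models, its local factor in Lemma \ref{L: ratio} is
\[
\frac{\#(E(K_v)/\Ver\,E^{(p)}(K_v))}{\#\ker(\Ver)(K_v)}=\frac{c_v(E)}{c_v(E^{(p)})}\,q_v^{a_v},
\]
where $c_v$ is the Tamagawa number and $a_v$ is the order of vanishing of the Hasse invariant. The ratio of Tamagawa numbers is $1/p$ at a split multiplicative place and $1$ elsewhere, and the Hasse invariant has a divisor of degree $(p-1)h$. Thus the product of the local factors is $p^{-s(E/K)}q^{(p-1)h}$, where $s(E/K)$ counts the split multiplicative places. Over $K'=K(\sqrt d)$ the product is $p^{-s(E/K')}q^{2(p-1)h}$. Kernels and cokernels over $K'$ decompose into plus and minus parts, and $s(E/K')=s(E/K)+s$. Dividing, we get $\tau=p^{-s}q^{(p-1)h}$ for $\Ver_d$, and its inverse for $\Fr_d$. This proves Corollary \ref{C: elliptic}.

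Lastly, let $A$ have dimension $g$ and $p$-rank at most one. The \'etale quotient and the multiplicative subgroup of $A[p]$ have order at most $p$. The remaining subquotient is infinitesimal and unipotent, so it is an iterated extension of copies of $\alpha_p$. Hence multiplication by $p$ is a composite of $2g$ isogenies $\phi_1,\ldots,\phi_{2g}$ of degree $p$ defined over $K$. The exact sequences $\Sel(\phi)\to\Sel(\psi\phi)\to\Sel(\psi)$ give
\[
\bigl(\#\Sel_p(A_d)\bigr)^{1/2g}\leq\prod_{i=1}^{2g}\bigl(\#\Sel(\phi_{i,d})\bigr)^{1/2g}\leq\frac1{2g}\sum_{i=1}^{2g}\#\Sel(\phi_{i,d}).
\]
For any $S$, the set of all twists is a finite union of $S$-families. Corollary \ref{C: bounded} therefore follows from Theorem \ref{T: main}.

\end{document}
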